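\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title{\textbf{Algebraic Polyhedra\\ and the Size of Bergman Kernels}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The purpose of this paper is to determine the size of the Bergman kernel on the diagonal, uniformly up to the boundary, for pseudoconvex domains of any dimension. We make no further assumption on the Levi form or on the type. We then draw the consequences for weighted Bergman kernels in $\C^n$.

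Let us start from the weighted problem. If $\varphi:\C^n\to\R$ is plurisubharmonic, $B_\varphi$ denotes the reproducing kernel of the space of entire functions that are square integrable against $e^{-2\varphi}$. When $n=1$ and $\varphi$ is a non-harmonic polynomial, one has (see Christ \cite{christ}, and \cite{mmo})
\begin{equation}\label{intro-one}
B_\varphi(z,z)e^{-2\varphi(z)}\approx\sum_{j,l\geq1}\left|\partial^j\dbar^l\varphi(z)\right|^{\frac{2}{j+l}}.
\end{equation}
Christ raised the problem of developing such a theory in several variables. Dall'Ara \cite{thesis,dallara} extended the upper bounds to $\C^n$, but on the diagonal they are not sharp in general. For $\varphi=|z_1|^2+|z_2|^4$ and $z_2$ large, the left-hand side of \eqref{intro-one} has size $|z_2|^2$, while a bound in terms of the largest eigenvalue of the complex Hessian gives $|z_2|^4$.

The same problem is classical for the Bergman kernel $K_\Omega(p)$ on the diagonal of a pseudoconvex domain $\Omega=\{r<0\}$. One would like to read its size off the Taylor coefficients of $r$ at $p$, as \eqref{intro-one} does. Uniform two-sided estimates are known for strongly pseudoconvex domains \cite{hormander}, for finite type in $\C^2$ (\cite{catlin}, see also \cite{nrsw}), for finite type and Levi corank one \cite{cho}, for convex and $\C$-convex domains \cite{mcneal,npz}, and under the geometric separation conditions of \cite{charpentier-dupain}. In each of these cases one inscribes in $\Omega$ a polydisc centered at $p$, in suitable coordinates, and shows that $K_\Omega(p)$ is comparable to the kernel of the polydisc. Further results concern non-tangential approach to $h$-extendible points \cite{bsy} and models governed by Newton polyhedra \cite{kamimoto,nagel-pramanik}.

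To our knowledge, no uniform description has been available in general, even for real-analytic domains in $\C^3$. Two difficulties appear in that dimension:
\begin{enumerate}
\item Near $p$, the domain need not resemble a polydisc. In the recent examples of Du \cite{du} and Edigarian \cite{edigarian}, the relevant slices are thin neighborhoods of a singular curve or of a curve of genus one.
\item No formula like \eqref{intro-one} can hold up to constants. Herbort \cite{herbort} showed that the kernel of $\{\re z_3+|z_1|^6+|z_1z_2|^2+|z_2|^6<0\}$ at $(0,0,-\delta)$ is comparable to $\delta^{-3}/\log(1/\delta)$.
\end{enumerate}

Our first result (Theorem \ref{poly-thm}) is that the classical method always succeeds once polydiscs are replaced by \emph{algebraic polyhedra of controlled degree}. Let $\Omega$ be a bounded pseudoconvex domain with Lipschitz boundary, let $p\in\Omega$ lie at a small distance $\delta$ from the boundary, and let $1\leq M\leq\log(1/\delta)$. Then
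\begin{equation}\label{intro-poly}
\frac14K_\Omega(p)\ \leq\ \inf_\Pi\ \max_g\ \frac{|g(p)|^2}{\int_\Pi|g|^2}\ \leq\ C\delta^{-\gamma/M}K_\Omega(p),
\end{equation}
where $\gamma$ depends only on $n$. Here $\Pi$ ranges over algebraic polyhedra inscribed in $\Omega$, and $g$ over a finite-dimensional space of algebraic functions on $\Pi$. Both are described by polynomials of degree $O(M^n)$ in $O(M^n)$ variables, and \emph{these bounds do not depend on $\Omega$ or $p$}. If $M\approx\log(1/\delta)$, then \eqref{intro-poly} determines the kernel up to a constant.

Keeping $M$ fixed instead, we obtain the general form of \eqref{intro-one} (Theorem \ref{jet-thm}). For every $n$ and $\eps>0$ there are an integer $L$ and a \emph{universal semialgebraic function} $\cK$ such that, for every smoothly bounded pseudoconvex domain $\Omega=\{r<0\}\subseteq\C^n$ and every $p\in\Omega$ close to the boundary,
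\begin{equation}\label{intro-jet}
K_\Omega(p)\leq\cK(T_p^Lr)\leq|r(p)|^{-\eps}K_\Omega(p).
\end{equation}
Here $T_p^Lr$ is the Taylor polynomial of $r$ at $p$ of degree $L$. By Herbort's example, some loss in \eqref{intro-jet} is unavoidable. Both theorems also apply to derivatives of the kernel, and hence to the Bergman metric.

In Section \ref{weight-sec} we come back to weights. For smooth plurisubharmonic $\varphi$ growing at least logarithmically, the analogue of \eqref{intro-jet} holds for the Abel means in $j$ of $B_{j\varphi}(z,z)e^{-2j\varphi(z)}$. For sums of squares of holomorphic polynomials, which include the model weights of \cite{thesis}, we give a finite formula with no averaging and no loss.

The polyhedra come from linear algebra. Multiplication by the coordinates acts on the jets of order less than $M$ of square integrable holomorphic functions, and so defines $n$ commuting matrices. We show that their \emph{approximate joint eigenvalues} lie in $\Omega$, and fill a part of $\Omega$ large enough to determine the kernel. This set is described by quadratic inequalities in $O(M^n)$ variables, however complicated $\Omega$ may be.

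Several ingredients are known. Viewing points of a domain as joint eigenvalues is classical in operator theory \cite{cowen-douglas}. The function $\log\omega$ of Section \ref{eig-sec} is a variant of Demailly's approximation \cite{demailly} of the pluricomplex Green function, and localization of the kernel to sublevel sets of the Green function appears in \cite{herbort2,blocki}. Approximation by algebraic domains is due to Stout \cite{stout} and to Demailly, Lempert and Shiffman \cite{dls}; see also \cite{nivoche} for approximation by analytic polyhedra. The new point is the bound on the degree, independent of the domain.

We should also say what is not done here. We prove no off-diagonal decay. The function $\cK$ is given by a finite minimax problem, which we do not reduce to a closed expression. For general weights we do not remove the average in $j$.

\section*{Notation}

Open sets need not be connected. If $U\subseteq\C^n$ is open, $A^2(U)$ is its Bergman space, with norm $\|\cdot\|_U$. We put $d_U(z):=\dist(z,\C^n\setminus U)$ and $U_\eta:=\{d_U>\eta\}$. If $U$ is pseudoconvex, then $-\log d_U$ is plurisubharmonic on $U$, and $U_\eta$ is pseudoconvex.

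An integer $k\geq0$ is fixed throughout, and $\xi=\sum_{|\alpha|\leq k}\xi_\alpha\partial^\alpha$ denotes a holomorphic differential operator with constant coefficients. We write $|\xi|$ for the Euclidean norm of $(\xi_\alpha)$, and define
\[
K_U(p;\xi):=\sup\left\{|\xi f(p)|^2:\ f\in A^2(U),\ \|f\|_U\leq1\right\}.
\]
Thus $K_U(p)=K_U(p;1)$. The quantity $K_U(p;\xi)$ decreases when $U$ increases.

The letter $A\geq1$ bounds the size and the regularity of our domains. Unless stated otherwise, $X\lesssim Y$ means $X\leq CY$ with $C$ depending only on $n$, $k$ and $A$. The thresholds implicit in ``$t$ is large'' and ``$\delta$ is small'' depend on the same data. In particular, none of these depend on $M$. Testing on monomials gives
\begin{equation}\label{trivial-lower}
|\xi|^2\lesssim K_U(p;\xi)\qquad\text{if }p\in U\subseteq B(p,A).
\end{equation}
Finally, $\chi:\R\to[0,1]$ is a fixed smooth function, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,+\infty)$.

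\section{Localization and division}\label{tools-sec}

We use three classical theorems. In each of them $U$ is a pseudoconvex open set and $\psi$ is plurisubharmonic on $U$.
\begin{enumerate}
\item[(H)] \emph{H\"ormander's estimate} \cite{hormander}, in the form given in the appendix of \cite{blocki}. Let $\alpha$ be a smooth $\dbar$-closed $(0,1)$-form such that $i\overline\alpha\wedge\alpha\leq H\,i\partial\dbar\psi$, with $H\geq0$ locally bounded. Then $\dbar u=\alpha$ has a solution with $\int_U|u|^2e^{-\psi}\leq\int_UHe^{-\psi}$. This holds in any dimension, and $U$ may be unbounded.
\item[(OT)] \emph{Extension from a point} \cite{ohsawa-takegoshi}. If $U\subseteq B(0,A)\subseteq\C^n$, $z\in U$ and $\psi(z)>-\infty$, there is a holomorphic $g$ on $U$ with $g(z)=1$ and $\int_U|g|^2e^{-\psi}\lesssim e^{-\psi(z)}$.
\item[(S)] \emph{Skoda's division theorem} \cite{skoda}. If $z\in\C^n$ and $f$ is holomorphic on $U\subseteq\C^n$, then $f=\sum_{i=1}^n(\zeta_i-z_i)g_i$ with $g_i$ holomorphic and
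\[
\int_U\frac{\sum_i|g_i(\zeta)|^2}{|\zeta-z|^{2n-1}}\leq(2n-1)\int_U\frac{|f(\zeta)|^2}{|\zeta-z|^{2n+1}},
\]
provided that the right-hand side is finite. This is Skoda's theorem with $q=n-1$ and $\alpha=\frac{2n-1}{2n-2}$ if $n\geq2$, and it is trivial if $n=1$.
\end{enumerate}

The next two lemmas are standard consequences.

\begin{lem}\label{loc-lem}
Let $U\subseteq\C^n$ be pseudoconvex and $p\in U$. Let $h:U\to[0,+\infty)$ be continuous, and positive and smooth on a dense open set whose complement is $\{h=0\}$. Assume that $\log h$ is plurisubharmonic and that $h(z)=O(|z-p|^2)$ near $p$.

Then for every $f\in A^2(\{h<1\})$ there is a holomorphic function $F$ on $U$, with the same derivatives of order $\leq k$ at $p$, such that
\[
\int_U\frac{|F|^2}{(1+h)^{n+k+1}}\leq C\int_{\{h<1\}}|f|^2,
\]
where $C$ depends only on $n$ and $k$. In particular, if $h$ is bounded,
\begin{equation}\label{loc-ineq}
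K_{\{h<1\}}(p;\xi)\leq C\Big(1+\sup_Uh\Big)^{n+k+1}K_U(p;\xi).
\end{equation}
\end{lem}

\begin{proof}
Put $\psi:=(n+k)\log h+\log(1+h)$ and $\alpha:=f\,\dbar(\chi(h))$. Where $h>0$, the plurisubharmonicity of $\log h$ gives
\[
i\partial\dbar\psi\geq\frac{h}{(1+h)^2}\,i\partial\log h\wedge\dbar\log h.
\]
Hence (H) applies with $H$ equal to a constant times $|f|^2$ on $\{\frac14\leq h\leq\frac12\}$, and to $0$ elsewhere. We obtain $u$ with $\dbar u=\alpha$ and $\int_U|u|^2e^{-\psi}\leq C\int_{\{h<1\}}|f|^2$.

Near $p$ the function $u$ is holomorphic and $|u|^2|z-p|^{-2(n+k)}$ is integrable, so $u$ vanishes to order at least $k+1$. Since $e^{-\psi}\geq(1+h)^{-n-k-1}$, we can take $F:=\chi(h)f-u$.
\end{proof}

\begin{lem}\label{div-lem}
Let $U\subseteq B(0,A)$ be pseudoconvex, $g\in A^2(U)$, $z\in\C^n$ and $0<\rho\leq1$. Put $f:=g$ if $\dist(z,U)\geq\rho$, and $f:=g-g(z)$ if $B(z,\rho)\subseteq U$. In both cases there are $g_i\in A^2(U)$ such that
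\[
f=\sum_{i=1}^n(\zeta_i-z_i)g_i,\qquad\sum_{i=1}^n\|g_i\|_U\lesssim\rho^{-2n-1}\|g\|_U.
\]
\end{lem}

\begin{proof}
By (S) we can achieve
\[
\sum_i\|g_i\|_U^2\lesssim\sup_{\zeta\in U}|\zeta-z|^{2n-1}\int_U\frac{|f|^2}{|\zeta-z|^{2n+1}}.
\]
In the first case, let $\rho':=\dist(z,U)$. The right-hand side is at most
\[
(\rho'+2A)^{2n-1}(\rho')^{-2n-1}\|g\|_U^2\lesssim\rho^{-2n-1}\|g\|_U^2.
\]
In the second case the supremum is $\lesssim1$. The Cauchy estimates give $\|f\|_U\lesssim\rho^{-n}\|g\|_U$, and $|f(\zeta)|\lesssim\rho^{-n-1}|\zeta-z|\,\|g\|_U$ on $B(z,\rho/2)$. Integrating separately over this ball and its complement, we bound the integral by a constant times $\rho^{-4n-1}\|g\|_U^2$.
\end{proof}

\section{Algebraic polyhedra}\label{poly-sec}

Given an integer $M\geq1$, we put
\[
b:=3n+11,\qquad N:=\binom{M+n-1}{n}\leq M^n,\qquad D:=2b(k+9)(n+N).
\]
Thus $N$ is the number of monomials of degree less than $M$ in $n$ variables. Points of $\C^n\times\C^N$ are written $(z,y)$, and $\pi(z,y):=z$.

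\begin{dfn}\label{poly-dfn}
Let $t>1$. A polyhedron of order $M$ at scale $t$, centered at $0$, is a pair $P=(Q,R)$ of holomorphic polynomial maps
\[
Q:\C^n\times\C^N\to\C^{nN+1},\qquad R:\C^n\times\C^N\to\C^N
\]
with the following properties:
\begin{enumerate}
\item[\emph{(a)}] $\deg R\leq D$, $\deg Q\leq2$, and the coefficients of $Q$ have modulus at most $t^b$,
\item[\emph{(b)}] the set $\Sigma:=\{|Q|<t\}$ is contained in the ball of center $0$ and radius $t^b$,
\item[\emph{(c)}] on $Z:=\{R=0,\ |Q|<1\}$, the map $\pi$ is injective and the matrix $\partial R/\partial y$ is invertible,
\item[\emph{(d)}] the set $\Pi:=\pi(Z)$ contains $B(0,t^{-b})$.
\end{enumerate}
We say that $P$ is inscribed in $U\subseteq\C^n$ if $\pi(\Sigma)\subseteq U$. Polyhedra centered at $p$ are defined by translation.
\end{dfn}

By (c), the set $\Pi$ is open and $Z$ is the graph of a holomorphic algebraic map $y:\Pi\to\C^N$. The map $z\mapsto Q(z,y(z))$ is proper from $\Pi$ to the unit ball, which explains the name. We attach to $P$ the finite-dimensional space
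\[
\cA_P:=\{z\mapsto q(z,y(z)):\ q\text{ a holomorphic polynomial of degree}\leq D\}\subseteq A^2(\Pi),
\]
and, if $p$ is the center of $P$, the quantity
\[
K_P(\xi):=\max\left\{|\xi g(p)|^2:\ g\in\cA_P,\ \|g\|_\Pi\leq1\right\}\leq K_\Pi(p;\xi).
\]

The only boundary regularity we need is the following.

\begin{dfn}\label{reg-dfn}
An open set $\Omega$ is $A$-regular at $p\in\Omega$ if $\Omega\subseteq B(p,A)$ and there is a unit vector $\nu$ such that
\[
d_\Omega(z+s\nu)\geq s/A\qquad\forall z\in\Omega\cap B(p,1/A),\quad\forall s\in(0,1/A].
\]
\end{dfn}

A bounded domain with Lipschitz boundary is $A$-regular, with a fixed $A$, at all points close to the boundary. We can now state our first main result.

\begin{thm}\label{poly-thm}
Let $\Omega\subseteq\C^n$ be pseudoconvex and $A$-regular at $p$, and assume that $\delta:=d_\Omega(p)$ is small. Put $t:=\delta^{-(n+k+2)}$ and let $1\leq M\leq\log t$. Consider the polyhedra $P$ of order $M$ at scale $t$ that are centered at $p$ and inscribed in $\Omega$.
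\begin{enumerate}
\item[\emph{(i)}] Every such $P$ satisfies $K_\Omega(p;\xi)\leq4K_P(\xi)$ for all $\xi$.
\item[\emph{(ii)}] There is one such $P$ for which
\[
K_P(\xi)\leq K_\Pi(p;\xi)\lesssim\delta^{-\gamma/M}K_\Omega(p;\xi)\qquad\forall\xi,
\]
where $\gamma:=2b(n+k+1)(n+k+2)$.
\end{enumerate}
\end{thm}

If $M\approx\log(1/\delta)$, the factor $\delta^{-\gamma/M}$ is bounded, and the three kernels in (ii) are comparable. The gap between $\{|Q|<1\}$ and $\{|Q|<t\}$ may look too wide for such a conclusion. However, the map $z\mapsto Q(z,y(z))$ that we construct behaves like a function vanishing to order $M$ at $p$. The gap therefore corresponds to a dilation by only $t^{1/M}$.

The proof has three parts:
\begin{enumerate}
\item In Section \ref{approx-sec} we approximate holomorphic functions on $\Sigma$ by polynomials of degree $D$. This gives (i).
\item In Section \ref{eig-sec} we construct $Q$, and in Section \ref{constr-sec} we construct $R$. The resulting polyhedron is almost optimal for a slightly smaller domain.
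\item In Section \ref{proof-sec} we use regularity to return to $\Omega$.
\end{enumerate}

\section{Approximation by polynomials of controlled degree}\label{approx-sec}

In this section $t$ is large and $M\leq\log t$. We put $m:=n+N$, so that $2\leq m\leq t-1$. The following is a quantitative Oka--Weil theorem, obtained by the usual $L^2$ method.

\begin{lem}\label{approx-lem}
Let $Q$ satisfy the conditions in \emph{(a)} and \emph{(b)} of Definition \ref{poly-dfn}. If $f$ is holomorphic on $\Sigma$ and $\int_\Sigma|f|^2\leq t^{(2b+1)m}$, there is a polynomial $q$ of degree at most $D$ such that
\[
|f-q|\leq t^{-b(k+2)}\qquad\text{on }\{|Q|<2\}.
\]
\end{lem}

A ball of radius $t^b$ in $\C^j$ has volume $\pi^jt^{2bj}/j!\leq e^\pi t^{2bj}$. Hence the hypothesis holds if $|f|\leq1$ on $\Sigma$. It also holds if $f=f_0\circ\pi$ with $\|f_0\|_{\pi(\Sigma)}\leq1$.

\begin{proof}
In this proof $C$ denotes absolute constants. Put
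\[
\ell:=\frac D2=b(k+9)m,\qquad\psi:=\ell\log(1+|Q|^2),\qquad\alpha:=f\,\dbar\big(\chi(|Q|^2/t^2)\big).
\]
The form $\alpha$ is smooth on $\C^m$, and $t/2\leq|Q|<t$ on its support. For $X\in\C^m$, the complex Hessian of $\psi$ at $X$ is at least $(1+|Q|^2)^{-2}|dQ(X)|^2$, while $\big|\partial|Q|^2(X)\big|\leq|Q|\,|dQ(X)|$. So (H) applies on $\C^m$, with $H=Ct^2|f|^2$ on the support of $\alpha$ and $H=0$ elsewhere. We obtain $u$ with $\dbar u=\alpha$ and
\begin{equation}\label{approx-u}
\int_{\C^m}\frac{|u|^2}{(1+|Q|^2)^\ell}\leq Ct^2\Big(\frac{4}{t^2}\Big)^{\ell}t^{(2b+1)m}.
\end{equation}
The entire function $q:=\chi(|Q|^2/t^2)f-u$ is square integrable against $(1+|Q|^2)^{-\ell}$. Since $\deg Q\leq2$, it is a polynomial of degree at most $2\ell=D$.

On $\{|Q|<3\}$ we have $u=f-q$ and $1+|Q|^2<10$. For $t\geq40$, inequality \eqref{approx-u} gives
\[
\int_{\{|Q|<3\}}|f-q|^2\leq Ct^{2-\ell+(2b+1)m}.
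\]
The map $Q$ has at most $(m+1)^2$ components, each with at most $(m+1)^2$ coefficients. On $B(0,2t^b)$ we therefore have $\|dQ\|\leq4(m+1)^3t^{2b}\leq t^{2b+4}$. If $|Q(x)|<2$, it follows that $B(x,t^{-2b-4})\subseteq\{|Q|<3\}$. This ball has volume at least $(t^{-4b-8}/m)^m\geq t^{-(4b+9)m}$. By the mean value inequality,
\[
|f(x)-q(x)|^2\leq Ct^{2-\ell+(6b+10)m}=Ct^{2-(b(k+3)-10)m}\leq Ct^{-2b(k+2)-6},
\]
where we used $m\geq2$ and $b\geq14$.
\end{proof}

\begin{prop}\label{upper-prop}
Let $U\subseteq B(0,A)$ be open. If $P$ is a polyhedron of order $M$ at scale $t$, centered at $0$ and inscribed in $U$, then $K_U(0;\xi)\leq4K_P(\xi)$ for every $\xi$.
\end{prop}

\begin{proof}
Choose $f\in A^2(U)$ with $\|f\|_U=1$ and $|\xi f(0)|^2=K_U(0;\xi)$. Lemma \ref{approx-lem}, applied to $f\circ\pi$, yields $g\in\cA_P$ such that $|f-g|\leq t^{-b(k+2)}$ on $\Pi$. Since $t$ is large, $\|g\|_\Pi^2\leq2$. By (d), the Cauchy estimates and \eqref{trivial-lower},
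\[
|\xi(f-g)(0)|\lesssim|\xi|\,t^{bk}t^{-b(k+2)}\lesssim t^{-2b}K_U(0;\xi)^{1/2}.
\]
Hence $|\xi g(0)|^2\geq\frac12K_U(0;\xi)$.
\end{proof}

\section{Approximate joint eigenvalues on a space of jets}\label{eig-sec}

The standing assumptions for this section and the next are:
\begin{equation}\label{standing}
\begin{gathered}
U\subseteq B(0,A)\text{ is pseudoconvex},\qquad t\text{ is large},\\
d_U(0)\geq t^{-1/2},\qquad1\leq M\leq\log t.
\end{gathered}
\end{equation}
No regularity of $U$ is required. We put $\eta:=1/t$, $W:=U_{\eta/2}$ and $a:=2n+7$, so that $b=a+n+4$.

Let $\mathcal H\subseteq A^2(W)$ be the subspace of functions vanishing to order at least $M$ at $0$. Since polynomials belong to $A^2(W)$, it has codimension $N$. Fix an orthonormal basis $e_1,\dots,e_N$ of $\mathcal H^\perp$, and put $e:=(e_1,\dots,e_N):W\to\C^N$. The continuous linear functionals on $A^2(W)$ that vanish on $\mathcal H$ are
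\[
\lambda_y(g):=\sum_{j=1}^N(g,e_j)\,y_j\qquad(y\in\C^N),
\]
and $\lambda_y$ has norm $|y|$. Notice that $\lambda_{e(z)}(g)$ is the value at $z$ of the projection of $g$ onto $\mathcal H^\perp$. Therefore the functional $g\mapsto\lambda_{e(z)}(g)-g(z)$ has norm
\[
\omega(z):=\sup\{|g(z)|:\ g\in\mathcal H,\ \|g\|_W\leq1\}.
\]

Evaluation at $z$ takes the value $1$ on the constant function $1$, and vanishes on multiples of $\zeta_i-z_i$. We measure how far $\lambda_y$ is from having these properties by the map $\Psi:\C^n\times\C^N\to\C^{nN+1}$ with components
\[
\lambda_y(1)-1\qquad\text{and}\qquad\lambda_y\big((\zeta_i-z_i)e_j\big)=\sum_{l=1}^N(\zeta_ie_j,e_l)\,y_l-z_iy_j,
\]
where $1\leq i\leq n$ and $1\leq j\leq N$. This is a polynomial map of degree $2$ with coefficients $\lesssim1$. It is small exactly when $y$ is a normalized approximate joint eigenvector, with eigenvalue $z$, of the $n$ matrices $\big((\zeta_ie_j,e_l)\big)_{j,l}$.

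Since $\mathcal H$ is invariant under multiplication by $\zeta_i-z_i$, we have
\begin{equation}\label{eig-ideal}
\big|\lambda_y\big((\zeta_i-z_i)g\big)\big|\leq|\Psi(z,y)|\,\|g\|_W\qquad\forall g\in A^2(W),\ \forall(z,y).
\end{equation}

The next proposition is the heart of the paper.

\begin{prop}\label{eig-prop}
\begin{enumerate}
\item[\emph{(i)}] If $z\in W$, then $|\Psi(z,e(z))|\lesssim\omega(z)$, and $|\Psi(z,y)-\Psi(z,y')|\lesssim|y-y'|$ for all $y,y'$.
\item[\emph{(ii)}] If $(z,y)$ is any point of $\C^n\times\C^N$ with $|\Psi(z,y)|<t^{-a}$, then $z\in U_\eta$ and $|y-e(z)|\leq1$.
\end{enumerate}
\end{prop}

We need a lemma to exclude approximate eigenvalues near the boundary of $W$.

\begin{lem}\label{eig-lem}
If $\eta/4<d_U(z)\leq\eta$, there is $g\in A^2(U_{\eta/8})$, vanishing to order at least $M$ at $0$, such that $g(z)=1$ and $\|g\|_{U_{\eta/8}}\lesssim t^5$.
\end{lem}

\begin{proof}
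The functions
\[
u_1(\zeta):=\log\frac{|\zeta|}{A},\qquad u_2(\zeta):=2\log\frac{\eta}{8d_U(\zeta)}
\]
are negative and plurisubharmonic on $U_{\eta/8}$. On the ball $\{|\zeta|\leq\sqrt\eta/2\}$ we have $d_U\geq\sqrt\eta/2$. In particular $z$ lies outside this ball, and on its boundary
\[
u_2\leq\log\frac{\eta}{16}<\log\frac{\sqrt\eta}{2A}=u_1.
\]
So the function $u$, equal to $u_1$ on the ball and to $\max\{u_1,u_2\}$ outside it, is negative and plurisubharmonic on $U_{\eta/8}$. Moreover $u(z)\geq u_2(z)\geq-\log64$.

Apply (OT) with $\psi=2(M+n)u$. The resulting function $g$ vanishes to order at least $M$ at $0$, because $|g|^2|\zeta|^{-2(M+n)}$ is integrable there. Since $\psi\leq0$ and $M\leq\log t$, its norm is $\lesssim64^{M}\leq t^5$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{eig-prop}]
(i) If $\mu$ is a continuous linear functional on $A^2(W)$ and $z\in W$, Bessel's inequality gives
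\[
|\mu(1)|^2+\sum_{i,j}\big|\mu\big((\zeta_i-z_i)e_j\big)\big|^2\leq\big(\|1\|_W^2+4nA^2\big)\|\mu\|^2.
\]
Apply this to $\mu(g)=\lambda_{e(z)}(g)-g(z)$, and then to $\mu=\lambda_{y-y'}$.

(ii) We have $|\lambda_y(1)-1|<t^{-a}$, so $|\lambda_y(1)|\geq\frac12$.

Suppose first that $d_U(z)\leq\eta/4$, which includes the case $z\notin U$. Then $\dist(z,W)\geq\eta/4$. By Lemma \ref{div-lem}, $1=\sum_i(\zeta_i-z_i)g_i$ on $W$, with $\sum_i\|g_i\|_W\lesssim t^{2n+1}$. Now \eqref{eig-ideal} gives $|\lambda_y(1)|\lesssim t^{2n+1-a}=t^{-6}$, a contradiction.

Suppose next that $\eta/4<d_U(z)\leq\eta$, and take $g$ from Lemma \ref{eig-lem}. Since $B(z,\eta/8)\subseteq U_{\eta/8}$, Lemma \ref{div-lem} gives
\[
g-1=\sum_i(\zeta_i-z_i)g_i\quad\text{on }U_{\eta/8},\qquad\sum_i\|g_i\|_{U_{\eta/8}}\lesssim t^{2n+6}.
\]
Restrict this identity to $W$ and apply $\lambda_y$. As $g|_W\in\mathcal H$, we have $\lambda_y(g)=0$. Hence $|\lambda_y(1)|\lesssim t^{2n+6-a}=t^{-1}$, again a contradiction.

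We conclude that $z\in U_\eta$, and so $B(z,\eta/2)\subseteq W$. Let $g\in\mathcal H^\perp$ have norm $1$. Lemma \ref{div-lem} and \eqref{eig-ideal} give $|\lambda_y(g)-g(z)\lambda_y(1)|\lesssim t^{2n+1-a}$. Since $|g(z)|\lesssim t^n$, we find
\[
\Big|\sum_j(g,e_j)\big(y_j-e_j(z)\big)\Big|=|\lambda_y(g)-g(z)|\lesssim t^{-6}.
\]
Taking the supremum over $g$, we obtain $|y-e(z)|\lesssim t^{-6}$.
\end{proof}

\section{Construction of an almost optimal polyhedron}\label{constr-sec}

By Proposition \ref{eig-prop}, the set $\{|\Psi|<t^{-a}\}$ is a thin tube around a piece of the graph of $e$. The map $e$ is transcendental in general, but the equation $y-e(z)=0$ of its graph is holomorphic on the tube. We can therefore replace it by a polynomial equation.

\begin{prop}\label{constr-prop}
Assume \eqref{standing}. There are a polyhedron $P$ of order $M$ at scale $t$, centered at $0$ and inscribed in $U_{1/t}$, and an open set $V\ni0$, such that
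\begin{equation}\label{constr-margin}
V+B(0,t^{-b})\subseteq\Pi
\end{equation}
and
\begin{equation}\label{constr-kernel}
K_V(0;\xi)\lesssim t^{2b(n+k+1)/M}K_{U_{1/t}}(0;\xi)\qquad\forall\xi.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the maps $Q$ and $R$.} Put $Q:=t^{a+1}\Psi$. Its coefficients have modulus at most $t^b$, and $\Sigma=\{|\Psi|<t^{-a}\}$. By part (ii) of Proposition \ref{eig-prop}, $\pi(\Sigma)\subseteq U_\eta$, and the map $y-e(z)$ is holomorphic and bounded by $1$ on $\Sigma$. Since $|e(z)|^2\leq K_W(z)\lesssim t^{2n}$ on $U_\eta$, condition (b) holds.

Apply Lemma \ref{approx-lem} to the $N\leq t$ components of $y-e(z)$. We obtain a polynomial map $R$ of degree at most $D$ such that
\[
R(z,y)=y-e(z)+E(z,y),\qquad|E|\leq t^{-b}\qquad\text{on }\{|Q|<2\}.
\]

\emph{Step 2: condition (c).} Put $\rho:=t^{-a-2}$, so that $t^{-b}=\rho\,t^{-n-2}$. By part (i) of Proposition \ref{eig-prop},
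\begin{equation}\label{constr-lip}
|Q(z,y)-Q(z,y')|\leq\rho^{-1}|y-y'|\qquad\forall z\in W.
\end{equation}
If $|Q(z,y_0)|<1$, it follows that $\{z\}\times\overline B(y_0,\rho)\subseteq\{|Q|<2\}$. The Cauchy estimates on complex lines then give, in operator norm,
\begin{equation}\label{constr-contr}
\Big\|\frac{\partial E}{\partial y}(z,y)\Big\|\leq\frac{2t^{-b}}{\rho}\leq\frac12\qquad\forall y\in\overline B(y_0,\rho/2).
\end{equation}
In particular $\partial R/\partial y$ is invertible on $Z$. If $(z,y)$ and $(z,y')$ both lie in $Z$, then $y-y'=E(z,y')-E(z,y)$. This implies first that $|y-y'|\leq2t^{-b}\leq\rho/2$, and then, by \eqref{constr-contr}, that $y=y'$.

\emph{Step 3: the set $V$.} We claim that $\Pi$ contains every $z\in W$ with $|Q(z,e(z))|<\frac12$. For such $z$, by \eqref{constr-contr}, the map $y\mapsto e(z)-E(z,y)$ is a contraction of $\overline B(e(z),\rho/2)$ into itself. Its fixed point satisfies $R(z,y)=0$, and $|Q(z,y)|<1$ by \eqref{constr-lip}. This proves the claim.

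Now define
\[
V:=\{z\in U_\eta:\ \omega(z)<t^{-a-3}\}.
\]
It contains $0$, because $\omega(0)=0$. Let $z\in V$ and $|z'-z|<t^{-b}$. Unit vectors of $A^2(W)$ have gradient $\lesssim t^{n+1}$ on $B(z,\eta/4)$, so
\[
\omega(z')\lesssim\omega(z)+t^{n+1-b}\lesssim t^{-a-3}.
\]
By part (i) of Proposition \ref{eig-prop}, $|Q(z',e(z'))|\lesssim t^{-2}$, and thus $z'\in\Pi$. This proves \eqref{constr-margin}, and condition (d) with it.

\emph{Step 4: the kernel of $V$.} The function $\omega^2$ is the sum of the squared moduli of an orthonormal basis of $\mathcal H$. Hence it is real-analytic and its logarithm is plurisubharmonic. It is positive away from $0$, since $\mathcal H$ contains the monomials of degree $M$, and it is $O(|z|^{2M})$ near $0$. So Lemma \ref{loc-lem} applies on $U_\eta$ to
\[
h:=\big(t^{a+3}\omega\big)^{2/M},
\]
and $\{h<1\}=V$. On $U_\eta$ we have $\omega\leq t^{n+1}$, and therefore $h\leq t^{2b/M}$. Inequality \eqref{constr-kernel} follows from \eqref{loc-ineq}.
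\end{proof}

\section{Proof of Theorem \ref{poly-thm}}\label{proof-sec}

It remains to compare $\Omega$ with its inner parallel sets. We allow a small radius $\rho$ in the next lemma, because this will be needed in Section \ref{jet-sec}.

\begin{lem}\label{stab-lem}
Let $\Omega$ be pseudoconvex and $A$-regular at $0$. Let $\delta>0$ be small, with $d_\Omega(0)\geq\delta/A$, and put $t:=\delta^{-(n+k+2)}$. If $\delta^{1/2}\leq\rho\leq1/A$ and $U:=\Omega\cap B(0,\rho)$, then $d_U(0)\geq t^{-1/2}$ and
\[
K_{U_{1/t}}(0;\xi)\lesssim\rho^{-2(n+k+1)}K_\Omega(0;\xi)\qquad\forall\xi.
\]
\end{lem}

\begin{proof}
We have $d_U(0)\geq\delta/A\geq\delta^{3/2}\geq t^{-1/2}$. Put $v:=2At^{-1}\nu$, with $\nu$ as in Definition \ref{reg-dfn}. Then
\[
\big(\Omega\cap B(0,\rho/2)\big)+v\subseteq U_{1/t}.
\]
Let $f\in A^2(U_{1/t})$ have norm $1$. The function $f(\cdot+v)$ has norm at most $1$ on $\Omega\cap B(0,\rho/2)$. Inequality \eqref{loc-ineq}, applied on $\Omega$ with $h=4|z|^2/\rho^2$, gives
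\[
|\xi f(v)|^2\lesssim\rho^{-2(n+k+1)}K_\Omega(0;\xi).
\]
Since $B(0,\delta/(2A))\subseteq U_{1/t}$, the Cauchy estimates and \eqref{trivial-lower} give
\[
|\xi f(v)-\xi f(0)|\lesssim|\xi|\,t^{-1}\delta^{-n-k-1}\leq|\xi|\lesssim K_\Omega(0;\xi)^{1/2}.
\]
The lemma follows from these two inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly-thm}]
We may assume that $p=0$. Part (i) is Proposition \ref{upper-prop}. For part (ii), let $U:=\Omega\cap B(0,1/A)$, and take $P$ and $V$ from Proposition \ref{constr-prop}. By Lemma \ref{stab-lem},
\[
K_P(\xi)\leq K_\Pi(0;\xi)\leq K_V(0;\xi)\lesssim t^{2b(n+k+1)/M}K_\Omega(0;\xi)=\delta^{-\gamma/M}K_\Omega(0;\xi).\qedhere
\]
\end{proof}

\section{Intermezzo: a semialgebraic substitute for the integral}\label{int-sec}

A subset of $\R^d$ is \emph{semialgebraic} if it is a finite Boolean combination of sets given by polynomial inequalities, and a function is semialgebraic if its graph is. We use three standard facts \cite{bcr}.
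\begin{enumerate}
\item A set defined from semialgebraic sets by Boolean operations and quantifiers over real variables is semialgebraic (Tarski--Seidenberg). In particular, derivatives, suprema and infima preserve semialgebraicity wherever they exist.
\item The length of the fiber over $s$ of a semialgebraic subset of $[-1,1]\times\R^d$ is a semialgebraic function of $s\in\R^d$. This follows from cylindrical decomposition.
\item A positive semialgebraic function on $(0,s_0)$ is asymptotic to $cs^\beta$ as $s\to0$, for some $c>0$ and some rational $\beta$.
\end{enumerate}

Integration does not preserve semialgebraicity, so we replace it by an iterated weak $L^1$ norm. If $h\geq0$ is bounded and semialgebraic on $[-1,1]^{2n}$, put
\[
I_jh:=\sup_{\lambda>0}\ \lambda\,\big|\{x_j\in[-1,1]:\ h>\lambda\}\big|,\qquad I(h):=I_{2n}\cdots I_2I_1h.
\]
Here $I_jh$ is a function of the remaining variables, so that $I(h)$ is a number.

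\begin{lem}\label{int-lem}
If $h$ depends semialgebraically on parameters, so does $I(h)$. Moreover, for $0<\theta<1$,
\[
I(h)\leq\int h,\qquad\int h^\theta\leq\Big(2+\frac{\theta}{1-\theta}\Big)^{2n}I(h)^\theta.
\]
\end{lem}

\begin{proof}
The first assertion follows from facts 1 and 2. For a function of one variable, Chebyshev's inequality gives $w:=I_1h\leq\int h$, and
\[
\int_{-1}^1h^\theta\leq\int_0^\infty\theta\lambda^{\theta-1}\min\Big\{2,\frac w\lambda\Big\}\,d\lambda\leq\Big(2+\frac{\theta}{1-\theta}\Big)w^\theta.
\]
Apply these inequalities to one variable at a time.
\end{proof}

\section{The kernel as a function of the Taylor coefficients}\label{jet-sec}

We can now state our second main result. We identify polynomials of bounded degree, and operators $\xi$, with their vectors of coefficients.

\begin{thm}\label{jet-thm}
Given $n$, $k$ and $\eps>0$, there are an integer $L$ and a semialgebraic function $\cK(T,\xi)$, defined for real polynomials $T$ on $\C^n$ of degree at most $L$, with the following property.

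Let $\Omega\subseteq B(p,A)$ be pseudoconvex, and assume that $\Omega\cap B(p,1/A)=\{r<0\}$, where:
\begin{enumerate}
\item[\emph{(a)}] $r\in C^{L+1}(B(p,1/A))$, and its derivatives of order $\leq L+1$ are bounded by $A$,
\item[\emph{(b)}] $|\nabla r(p)|\geq1/A$,
\item[\emph{(c)}] $\delta:=-r(p)$ is positive and smaller than a constant depending on $n$, $k$, $\eps$ and $A$.
\end{enumerate}
If $T$ is the Taylor polynomial of degree $L$ of $r(p+\cdot)$ at $0$, then
\[
K_\Omega(p;\xi)\leq\cK(T,\xi)\leq\delta^{-\eps}K_\Omega(p;\xi)\qquad\forall\xi.
\]
The same holds if each coefficient of $T$ is changed by at most $\delta^L$.
\end{thm}

Notice that $\cK$ depends neither on $\Omega$ nor on $A$. For a smoothly bounded pseudoconvex domain with a fixed defining function, the hypotheses hold at all points $p\in\Omega$ close enough to the boundary. The proof gives $L=O(1/\eps)$ as $\eps\to0$.

\begin{proof}
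In this proof constants may also depend on $\eps$. Choose integers $M$, $j\geq2$ and $L$ such that
\[
M\geq\frac{8b(2n+k+1)(n+k+2)}{\eps},\qquad j\geq\frac{8(n+k+1)}{\eps},\qquad L=j(2n+2k+5).
\]

\emph{Step 1: definition of $\cK$.} If $-1<T(0)<0$, put
\[
\delta_T:=-T(0),\qquad t:=\delta_T^{-(n+k+2)},\qquad\rho:=\delta_T^{1/j},
\]
\[
\Omega_T:=\{z\in B(0,\rho):\ T(z)<-t^{-2}\}.
\]
Define
\begin{equation}\label{jet-def}
\cK(T,\xi):=4\,\inf_P\ \sup\left\{|\xi g(0)|^2:\ g\in\cA_P,\ I\big(|g|^2\mathbf 1_\Pi\big)\leq1\right\},
\end{equation}
where $P$ ranges over the polyhedra of order $M$ at scale $t$, centered at $0$ and inscribed in $\Omega_T$. For these, $\Pi\subseteq B(0,1)\subseteq[-1,1]^{2n}$. We put $\cK:=0$ if \eqref{jet-def} is infinite or $T(0)\notin(-1,0)$.

Since $M$ is fixed, $P=(Q,R)$ and the polynomial $q$ defining $g$ range over fixed finite-dimensional spaces. The conditions of Definition \ref{poly-dfn} and the inclusion $\pi(\Sigma)\subseteq\Omega_T$ are expressed by quantifiers and semialgebraic relations. The same is true of the graph of $g$, which is $\{(z,q(z,y)):(z,y)\in Z\}$. By fact 1 and Lemma \ref{int-lem}, $\cK$ is semialgebraic.

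\emph{Step 2: comparison of $\Omega_T$ with $\Omega$.} Let $\Omega$, $r$ and $T$ be as in the statement, with $p=0$. Then $\delta/2\leq\delta_T\leq2\delta$. Put $\nu:=-\nabla r(0)/|\nabla r(0)|$. On a ball $B(0,c)$, with $c$ depending only on $n$ and $A$, we have $\partial_\nu r\leq-1/(2A)$. At the points of $\Omega$ in this ball we also have $|r|\lesssim d_\Omega$. Hence $\Omega$ is $A'$-regular at $0$ and $d_\Omega(0)\geq\delta_T/A'$, for some $A'$ depending only on $n$ and $A$.

Put $U:=\Omega\cap B(0,\rho)$. On $B(0,\rho)$ we have $|r-T|\lesssim\rho^L=\delta_Tt^{-2}$, so $|r-T|\leq t^{-2}$ there. If $z\in U_{1/t}$, then $z-\nu/(2t)\in U$, and therefore $r(z)<-1/(4At)$. We conclude that
\begin{equation}\label{jet-incl}
U_{1/t}\subseteq\Omega_T\subseteq\Omega.
\end{equation}

\emph{Step 3: the first inequality.} By \eqref{jet-incl}, every $P$ in \eqref{jet-def} is inscribed in $\Omega$. Since $I(|g|^2\mathbf 1_\Pi)\leq\|g\|_\Pi^2$, the supremum in \eqref{jet-def} is at least $K_P(\xi)$. By Proposition \ref{upper-prop}, the right-hand side of \eqref{jet-def} is at least $K_\Omega(0;\xi)$.

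\emph{Step 4: the second inequality.} Take $P$ and $V$ from Proposition \ref{constr-prop}, applied to $U$. By \eqref{jet-incl}, $P$ is inscribed in $\Omega_T$. Let $g\in\cA_P$ satisfy $I(|g|^2\mathbf 1_\Pi)\leq1$, and put $\theta:=M/(M+1)$. Lemma \ref{int-lem} gives $\int_\Pi|g|^{2\theta}\lesssim1$. As $|g|^{2\theta}$ is subharmonic, \eqref{constr-margin} yields $\sup_V|g|^{2\theta}\lesssim t^{2nb}$. Hence
\[
\int_V|g|^2\leq\Big(\sup_V|g|^{2\theta}\Big)^{1/M}\int_V|g|^{2\theta}\lesssim t^{2nb/M}.
\]
Using \eqref{constr-kernel}, Lemma \ref{stab-lem}, and our choice of $M$ and $j$, we find
\[
|\xi g(0)|^2\leq K_V(0;\xi)\int_V|g|^2\lesssim t^{2b(2n+k+1)/M}\rho^{-2(n+k+1)}K_\Omega(0;\xi)\lesssim\delta^{-\eps/2}K_\Omega(0;\xi).
\]
So \eqref{jet-def} is finite, and it is at most $\delta^{-\eps}K_\Omega(0;\xi)$ when $\delta$ is small.
\end{proof}

\section{Corollaries of Theorem \ref{jet-thm}}\label{cor-sec}

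In this section $\Omega=\{r<0\}$ is a smoothly bounded pseudoconvex domain with defining function $r$. We denote by $\beta_\Omega(p;X)$ the length of $X\in\C^n$ in the Bergman metric at $p$.

\begin{cor}\label{metric-cor}
Given $n$ and $\eps>0$, there are an integer $L$ and a semialgebraic function $\mathcal B$, independent of $\Omega$, such that
\[
|r(p)|^{\eps}\,\mathcal B(T_p^Lr,X)\leq\beta_\Omega(p;X)^2\leq|r(p)|^{-\eps}\,\mathcal B(T_p^Lr,X)
\]
for all $X\in\C^n$ and all $p\in\Omega$ close to the boundary.
\end{cor}

\begin{proof}
Identify $X$ with the operator $\sum_iX_i\partial/\partial z_i$. The extremal description of the metric and the Hahn--Banach theorem give
\[
K_\Omega(p)\,\beta_\Omega(p;X)^2=\sup\{|Xf(p)|^2:\ f(p)=0,\ \|f\|_\Omega\leq1\}=\min_{c\in\C}K_\Omega(p;X+c).
\]
Apply Theorem \ref{jet-thm} with $k=1$, and take $\mathcal B(T,X):=\inf_c\cK(T,X+c)/\cK(T,1)$, extended by $0$ where the denominator vanishes.
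\end{proof}

The next result covers tangential approach of any finite order.

\begin{cor}\label{arc-cor}
Let $p:[0,1]\to\overline\Omega$ be a $C^\infty$ arc with $p(0)\in\partial\Omega$, such that $r\circ p$ vanishes to finite order at $0$. Then the limits
\[
\lim_{s\to0}\frac{\log K_\Omega(p(s))}{\log(1/s)}\qquad\text{and}\qquad\lim_{s\to0}\frac{\log\beta_\Omega(p(s);X)}{\log(1/s)}\quad(X\neq0)
\]
exist and are finite.
\end{cor}

\begin{proof}
Let $|r(p(s))|\approx s^m$, and fix $\eps>0$. The coefficients of $T^L_{p(s)}r$ are smooth functions of $s$. Replace them by their Taylor polynomials in $s$ of degree $mL$, and call $T_s$ the resulting polynomial. The errors are $O(s^{mL+1})$, so the last assertion of Theorem \ref{jet-thm} applies to $T_s$ for small $s$.

By fact 3 of Section \ref{int-sec}, $\cK(T_s,1)$ is asymptotic to a constant times a power of $s$. Hence the upper and lower limits of the first quotient are finite and differ by at most $m\eps$. Let $\eps\to0$. The same argument applies to $\mathcal B(T_s,X)$.
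\end{proof}

\section{Weighted Bergman kernels}\label{weight-sec}

We return to the problem we started from. Put
\[
\varrho_\varphi(z):=B_\varphi(z,z)e^{-2\varphi(z)}.
\]
The coefficients $\tau^{-2}je^{-j/\tau}$ below have sum close to $1$ for large $\tau$, so the next theorem concerns an average of the densities $\varrho_{j\varphi}$.

\begin{thm}\label{weight-thm}
Given $n$ and $\eps>0$, there are an integer $L$ and a semialgebraic function $\Lambda$ with the following property. Let $\varphi\in C^\infty(\C^n)$ be plurisubharmonic, with $\liminf_{z\to\infty}\varphi(z)/\log|z|>0$, and let $E\subseteq\C^n$ be compact. Then there is $\tau_0$ such that
\[
\tau^{-\eps}\Lambda(\tau,T_p^L\varphi)\leq\frac1{\tau^2}\sum_{j\geq1}je^{-j/\tau}\varrho_{j\varphi}(p)\leq\tau^{\eps}\Lambda(\tau,T_p^L\varphi)\qquad\forall p\in E,\ \forall\tau\geq\tau_0.
\]
\end{thm}

\begin{proof}
Constants may depend on $\varphi$ and $E$, and we assume $\tau\geq1$. Put $\varphi_0(z):=\varphi(p+z)-\varphi(p)$ and $w_0:=e^{-1/(2\tau)}\in(\frac12,1)$. Consider the pseudoconvex Hartogs domain
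\[
G:=\{(z,w)\in\C^n\times\C:\ |w|<e^{-\varphi_0(z)}\}.
\]
The function $f(z)w^{j-1}$ has squared norm $\frac\pi j\int|f|^2e^{-2j\varphi_0}$ on $G$, and different powers of $w$ are orthogonal. This gives the familiar formula
\begin{equation}\label{weight-fr}
K_G(0,w_0)=\frac{1}{\pi w_0^2}\sum_{j\geq1}je^{-j/\tau}\varrho_{j\varphi}(p).
\end{equation}

Let $\Omega$ be the part of the unit ball of $\C^{n+1}$ where
\[
r(z,v):=\re v+\varphi_0(z)-\frac1{2\tau}<0.
\]
The map $(z,v)\mapsto(z,w_0e^v)$ sends $\Omega$ biholomorphically onto an open set $G'\subseteq G$, and $K_\Omega(0)=w_0^2K_{G'}(0,w_0)$.

By the growth assumption, there is an integer $l\geq1$ such that $w$ and $w^lz$ are bounded on $G$, uniformly for $p\in E$. Hence
\[
h:=16^{\,l+1}\big(|w^lz|^2+|w-w_0|^2\big)
\]
is bounded on $G$. Where $h<1$ we have $|w|>\frac14$, $|z|<\frac14$ and $|\log(w/w_0)|<\frac14$, so $G\cap\{h<1\}\subseteq G'$. By \eqref{loc-ineq},
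\[
K_G(0,w_0)\leq K_{G'}(0,w_0)\leq K_{G\cap\{h<1\}}(0,w_0)\leq CK_G(0,w_0).
\]
Thus \eqref{weight-fr} is comparable to $K_\Omega(0)$.

Now apply Theorem \ref{jet-thm} to $\Omega$, in dimension $n+1$, with $k=0$, with $\eps/2$ in place of $\eps$, and with $\delta=1/(2\tau)$. The conclusion holds with
\[
\Lambda(\tau,S):=\tau^{-2}\,\cK\Big(\re v+S(z)-S(0)-\frac1{2\tau},\ 1\Big).\qedhere
\]
\end{proof}

For sums of squares, such as the model weights of \cite{thesis}, the weight itself provides the right polyhedron, and Lemma \ref{loc-lem} alone gives a sharp formula.

\begin{prop}\label{squares-prop}
Let $F:\C^n\to\C^m$ be a non-constant holomorphic polynomial map of degree at most $d$, and let $\varphi=|F|^2$. Then, for every $p\in\C^n$,
\[
\varrho_\varphi(p)\approx\max\left\{|q(p)|^2:\ \deg q\leq(n+1)d,\ \int_{\C^n}\frac{|q|^2}{(1+|F-F(p)|^2)^{n+1}}\leq1\right\},
\]
where $q$ ranges over holomorphic polynomials and the constants depend only on $n$.
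\end{prop}

\begin{proof}
The functions $\varphi$ and $h:=|F-F(p)|^2$ differ by the real part of an entire function. Hence $\varrho_\varphi(p)=\varrho_h(p)=B_h(p,p)$, which is the supremum of $|f(p)|^2$ over entire functions with $\int|f|^2e^{-2h}\leq1$.

Replacing $e^{-2h}$ by $(1+h)^{-n-1}$ changes this supremum only by a bounded factor. In one direction this is because $e^{-2h}\leq C_n(1+h)^{-n-1}$. In the other it follows from Lemma \ref{loc-lem} with $k=0$, since $e^{-2h}\geq e^{-2}$ on $\{h<1\}$. Finally, an entire function that is square integrable against $(1+h)^{-n-1}$ is a polynomial of degree at most $(n+1)d$.
\end{proof}

\end{document}
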